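\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}

\begin{document}

\title{\bf Perron's method and comparison for smooth degenerate elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when smooth dependence on $x$ makes the degenerate elliptic equation $u=F(x,D^2u)$ well posed, for $F$ Lipschitz in the Hessian with $x$-derivatives of linear growth. In dimensions one and two, $C^{1,1}$ dependence implies the comparison principle with no structure condition. In every dimension $n\ge3$ comparison fails for a real analytic, strictly elliptic $F$, and for $n\geq4$ this equation has no continuous viscosity solution in a ball. For equations involving the gradient and the fractional Laplacian of order $\sigma$, in dimensions $n\ge2$, smoothness in $x$ guarantees comparison if and only if $\sigma\le1$.
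\end{abstract}

\section{Introduction}

We consider the Dirichlet problem
\begin{equation}\label{eq:gen}
\left\{\begin{array}{ll} I(x,u(x),u(\cdot))=0&\text{in }\Omega,\\ u=g&\text{in }\Omega^c,\end{array}\right.
\end{equation}
where $\Omega\subset\R^n$ is bounded and open, $g$ is bounded and continuous, and $I$ is a degenerate elliptic operator, local or nonlocal, which is not translation invariant. Given suitable barriers, Perron's method produces a possibly discontinuous viscosity solution of \eqref{eq:gen}. This is due to H. Ishii \cite{Is1,Is2} for local operators and to C. Mou \cite{Mou} for general nonlocal ones. Mou also proved that the solution is continuous when $I$ is uniformly elliptic. In the degenerate case his theorem leaves continuity conditional on the comparison principle.

We ask whether enough smoothness of $I$ in $x$ removes that condition. The basic case is
\begin{equation}\label{eq:F}
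u-F(x,D^2u)=0,
\end{equation}
where $F(x,X)$ is nondecreasing and Lipschitz in $X$, and its derivatives in $x$ grow at most linearly in $X$. These are the bounds satisfied by a linear operator with smooth coefficients.

The answer is positive in the classical situations. For first order equations the analogous bound $|D_xH|\le C(1+|p|)$ gives comparison. Linear degenerate equations with $C^2$ coefficients are covered by the theory of O. A. Oleinik \cite{OR}. M. I. Freidlin \cite{Fr} and R. S. Phillips and L. Sarason \cite{PS} showed that a nonnegative matrix with bounded second derivatives has a Lipschitz square root. Together with the work of R. Jensen \cite{Je} and Ishii \cite{Is2}, this gives comparison for Bellman--Isaacs equations with uniformly $C^{1,1}$ diffusion matrices and equicontinuous running costs. For uniformly elliptic $F$, Lipschitz dependence on $x$ is enough, by Ishii and P.-L. Lions \cite{IL}.

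For a general $F$ one assumes instead the structure condition of M. G. Crandall, Ishii and Lions \cite[(3.14)]{CIL}: for some modulus $\omega$,
\begin{equation}\label{eq:CIL}
\begin{gathered}
F(x,X)-F(y,Y)\le\omega(\alpha|x-y|^2+|x-y|)\quad\text{whenever}\\
-3\alpha\begin{pmatrix}\mathrm{Id}&0\\0&\mathrm{Id}\end{pmatrix}\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le3\alpha\begin{pmatrix}\mathrm{Id}&-\mathrm{Id}\\-\mathrm{Id}&\mathrm{Id}\end{pmatrix}.
\end{gathered}
\end{equation}
Other sufficient conditions can be found in \cite{Ba,BR,Br1,CP,KK}, and for nonlocal operators in \cite{BI,CS,GMS,MS}. The counterexamples known to us rely on coefficients of limited regularity \cite{Br2,Na}, on the absence of a zeroth order term, or on superlinear growth. As far as we know, it was not known whether \eqref{eq:CIL} is needed at all for a smooth $F$ of linear growth. We show that the answer depends on the dimension.

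In Section 3 we prove that \emph{for $n\le2$, comparison holds for every $F$ which is $C^{1,1}$ in $x$ with linear growth} (Theorem \ref{thm:plane}). No convexity, ellipticity or Bellman--Isaacs representation is assumed, and \eqref{eq:CIL} may fail (Remark \ref{rem:CIL}). The proof starts from Glaeser's inequality \cite{Gl}, which also underlies the linear theory. In the plane it bounds the leading error in the doubling of variables by $|x-y|\,|\det Z|^{1/2}$, for a matrix $Z$ between the two Hessians. We then choose a penalization with small Monge--Amp\`ere density. Its construction rests on a logarithmic divergence, in the spirit of T. Yamada and S. Watanabe \cite{YW}.

In Section 4 we prove that \emph{for $n\geq3$, comparison fails for a real analytic $F$ such that $D_XF$ is positive definite and has bounded derivatives of all orders. For $n\geq4$, this equation has no continuous viscosity solution in a ball, whatever the boundary values} (Theorem \ref{thm:main} and Corollary \ref{cor:an}). Thus no amount of smoothness upgrades the discontinuous solution of \cite{Mou} to a continuous one. The failure persists under small bounded perturbations of the operator, including nonlocal ones. In the example, a supersolution is small on a line, while a spiral of subsolutions carries a value of order one arbitrarily close to that line.

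In Section 5 we treat operators depending on $Du$ and on the fractional Laplacian of order $\sigma$. For $n\ge2$, smoothness in $x$ with linear growth implies comparison exactly when $\sigma\le1$.

Two limitations should be noted. We do not know whether a continuous solution of \eqref{eq:F} can fail to exist when $n=3$. Also, none of our examples is uniformly elliptic, so the uniqueness question for uniformly elliptic nonlocal equations discussed in \cite{Mou,MS} is not settled here.

\section{Notation and definitions}

The open ball of radius $r$ about the origin is $B_r$. The space $\Sn$ of symmetric matrices carries the operator norm $|X|$. We write $u^*$ and $u_*$ for the upper and lower semicontinuous envelopes of $u$. We fix a smooth nondecreasing $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$.

The following conditions on a continuous function $F:\R^n\times\Sn\to\R$ will be used. Here $\Lambda$ is a positive constant.
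\begin{itemize}
\item[(F0)] $F(x,X)\le F(x,Y)$ if $X\le Y$.
\item[(F1)] $|F(x,0)|\le\Lambda$ and $|F(x,X)-F(x,Y)|\le\Lambda|X-Y|$.
\item[(F2)] $F(\cdot,X)\in C^{1,1}(\R^n)$ and $|D_x^2F(x,X)|\le\Lambda(1+|X|)$.
\item[(F3)] $F$ is $C^\infty$, and $F(\cdot,0)$ and $D_XF$ are bounded together with all their derivatives.
\end{itemize}
Integrating $D_XF$ from $0$ to $X$, we see that (F3) gives $|D_x^kF|\le C_k(1+|X|)$ for every $k$. In particular it implies (F1) and (F2).

\begin{definition}
A bounded upper semicontinuous function $u$ on $\R^n$ is a subsolution of $I=0$ in $\Omega$ if $I(x,u(x),\varphi(\cdot))\le0$ whenever $\varphi\in C^2_b(\R^n)$ and $u-\varphi$ has a global maximum at $x\in\Omega$. Supersolutions are defined symmetrically. A bounded function $u$ is a discontinuous solution of $I=0$ in $\Omega$ if $u^*$ is a subsolution and $u_*$ is a supersolution. It is a discontinuous solution of \eqref{eq:gen} if moreover $u^*\le g\le u_*$ in $\Omega^c$.
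\end{definition}

Equation \eqref{eq:F} corresponds to $I(x,r,\varphi(\cdot))=r-F(x,D^2\varphi(x))$. For this operator, global extrema can be replaced by local ones as usual. We use Perron's method in the following form, see \cite[Theorem 3.2]{Mou} and \cite{Is2}.

\begin{theorem}\label{thm:per}
Assume {\rm(F0)}. Let $\underline u\le\bar u$ be bounded continuous functions, respectively a subsolution and a supersolution of \eqref{eq:F} in $\Omega$, with $\underline u=\bar u=g$ in $\Omega^c$. Then the Dirichlet problem for \eqref{eq:F} has a discontinuous solution $w$ with $\underline u\le w\le\bar u$.
\end{theorem}

\section{Comparison principle in the plane}

For $Z\in\Sn$ let $\mu(Z):=\min\{|Z^+|,|Z^-|\}$, where $Z^\pm$ are the positive and negative parts of $Z$. The first two lemmas hold in every dimension.

\begin{lemma}\label{lem:gl}
Assume {\rm(F0)--(F2)}. Suppose that $F(x,Z)\geq-R$ and $F(y,Z)\le R$, and let $\delta=|x-y|$. Then, with $C$ depending only on $\Lambda$ and $R$,
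\[
F(x,Z)-F(y,Z)\le C\Big(\delta(1+|Z|)^{1/2}(1+\mu(Z))^{1/2}+\delta^2(1+|Z|)\Big).
\]
\end{lemma}
\begin{proof}
Let $h\geq0$ be a function on $\R^n$ with $|D^2h|\le A$. Taylor's formula at the point $a-Dh(a)/A$ gives Glaeser's inequality $|Dh(a)|^2\le2Ah(a)$. Hence
\begin{equation}\label{eq:gl}
h(b)-h(a)\le\sqrt{2Ah(a)}\,|b-a|+\tfrac A2|b-a|^2 .
\end{equation}
Put $\mu=\mu(Z)$ and $A=\Lambda(1+|Z|)$.

If $\mu=|Z^-|$, then $Z\geq-\mu\,\mathrm{Id}$. So $h:=F(\cdot,Z)+\Lambda(1+\mu)$ is nonnegative by (F0) and (F1), and $h(y)\le R+\Lambda(1+\mu)$. We apply \eqref{eq:gl} with $a=y$ and $b=x$.

If $\mu=|Z^+|$, then $h:=\Lambda(1+\mu)-F(\cdot,Z)$ is nonnegative and $h(x)\le R+\Lambda(1+\mu)$. We apply \eqref{eq:gl} with $a=x$ and $b=y$.
\end{proof}

The next lemma is a variant of a standard matrix computation, see for instance \cite{BR}.

\begin{lemma}\label{lem:mat}
Let $A,X,Y\in\Sn$, with $A$ positive definite, satisfy
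\begin{equation}\label{eq:XY}
X\xi\cdot\xi-Y\zeta\cdot\zeta\le2A(\xi-\zeta)\cdot(\xi-\zeta)\quad\text{for all }\xi,\zeta\in\R^n .
\end{equation}
Then there is $Z\in\Sn$ with $X\le Z\le Y$, $|Z|\le4|A|$ and $|\det Z|\le4^n\det A$.
\end{lemma}
\begin{proof}
Let $B=4A$, $\tilde X=B^{-1/2}XB^{-1/2}$ and $\tilde Y=B^{-1/2}YB^{-1/2}$. Taking $\zeta=0$ in \eqref{eq:XY} gives $\tilde X\le\frac12\mathrm{Id}$. Let $\tilde Z=\tilde X(\mathrm{Id}-\tilde X)^{-1}$. By \eqref{eq:XY},
\[
\tilde Y\zeta\cdot\zeta\geq\sup_\xi\big\{\tilde X\xi\cdot\xi-|\xi-\zeta|^2\big\}=\tilde Z\zeta\cdot\zeta .
\]
For $\lambda\le\frac12$ we have $\lambda\le\frac\lambda{1-\lambda}$ and $|\frac\lambda{1-\lambda}|\le1$. Thus $\tilde X\le\tilde Z\le\tilde Y$ and $|\tilde Z|\le1$. The matrix $Z=B^{1/2}\tilde ZB^{1/2}$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:pen}
For $\kappa,\epsilon>0$ and $z\in\R^n$, $n\le2$, define
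\[
\phi_\epsilon(z):=\int_0^{|z|}\rho(s)\,ds,\qquad\rho(s):=\kappa\sqrt{\log(1+s^2/\epsilon^2)} .
\]
Then $\phi_\epsilon$ is smooth, $D^2\phi_\epsilon$ is positive definite, and $|z|^2|D^2\phi_\epsilon(z)|\le2\phi_\epsilon(z)$. If $n=2$, then $|z|^2\det D^2\phi_\epsilon(z)\le\kappa^2$. As $\epsilon\to0$, $\phi_\epsilon\to+\infty$ uniformly outside every neighborhood of the origin.
\end{lemma}
\begin{proof}
The quotient $\rho(s)/s$ is a smooth, positive, decreasing function of $s^2$. So $\phi_\epsilon$ is smooth, $0<\rho'(s)\le\rho(s)/s$, and $\int_0^s\rho\geq s\rho(s)/2$. With $s=|z|$, the eigenvalues of $D^2\phi_\epsilon(z)$ are $\rho'(s)$ and, if $n=2$, $\rho(s)/s$. This gives the first inequality. The second follows from
\[
s\rho(s)\rho'(s)=\frac{\kappa^2s^2}{\epsilon^2+s^2}\le\kappa^2 .
\]
The last assertion holds because $\rho(s)$ increases to $+\infty$ as $\epsilon\to0$, for each $s>0$.
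\end{proof}

\begin{theorem}\label{thm:plane}
Let $n\le2$ and assume {\rm(F0)--(F2)}. Let $u$ be a subsolution and $v$ a supersolution of \eqref{eq:F} in $\Omega$, with $u\le v$ on $\partial\Omega$. Then $u\le v$ in $\Omega$.
\end{theorem}
\begin{proof}
Suppose that $m:=\max_{\bar\Omega}(u-v)>0$, and let $R$ bound $|u|$ and $|v|$. Fix $\kappa>0$. Let $(x_\epsilon,y_\epsilon)$ maximize $u(x)-v(y)-\phi_\epsilon(x-y)$ over $\bar\Omega\times\bar\Omega$. Put $z_\epsilon=x_\epsilon-y_\epsilon$ and $\delta=|z_\epsilon|$. Then
\begin{equation}\label{eq:max}
u(x_\epsilon)-v(y_\epsilon)\geq m+\phi_\epsilon(z_\epsilon).
\end{equation}
By Lemma \ref{lem:pen}, $\delta\to0$ as $\epsilon\to0$. By semicontinuity, the upper limit of the left side of \eqref{eq:max} is at most $m$, and every limit point of $x_\epsilon$ is a maximum point of $u-v$. Hence $\phi_\epsilon(z_\epsilon)\to0$, and $x_\epsilon,y_\epsilon\in\Omega$ for small $\epsilon$.

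Let $A=D^2\phi_\epsilon(z_\epsilon)$. The theorem on sums \cite[Theorem 3.2]{CIL} gives, for each $\nu>0$, matrices $X,Y$ in the closed superjet of $u$ at $x_\epsilon$ and the closed subjet of $v$ at $y_\epsilon$, with
\[
X\xi\cdot\xi-Y\zeta\cdot\zeta\le(A+2\nu A^2)(\xi-\zeta)\cdot(\xi-\zeta).
\]
For $\nu=1/(2|A|)$ this implies \eqref{eq:XY}. Let $Z$ be given by Lemma \ref{lem:mat}. By (F0),
\[
u(x_\epsilon)\le F(x_\epsilon,X)\le F(x_\epsilon,Z),\qquad v(y_\epsilon)\geq F(y_\epsilon,Y)\geq F(y_\epsilon,Z).
\]
By Lemma \ref{lem:pen}, $\delta^2|Z|\le8\phi_\epsilon(z_\epsilon)\to0$.

If $n=1$, then $\mu(Z)=0$. If $n=2$, then either $Z$ is semidefinite and $\mu(Z)=0$, or $|Z|\mu(Z)=|\det Z|$. In all cases $\delta^2|Z|\mu(Z)\le16\kappa^2$. Since $\mu(Z)\le|Z|$, Lemma \ref{lem:gl} gives
\[
m\le F(x_\epsilon,Z)-F(y_\epsilon,Z)\le C\Big(\big(\delta^2+2\delta^2|Z|+16\kappa^2\big)^{1/2}+\delta^2+\delta^2|Z|\Big).
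\]
Letting $\epsilon\to0$ we obtain $m\le4C\kappa$. The constant $C$ does not depend on $\kappa$, so this is false for small $\kappa$.
\end{proof}

\begin{corollary}
Let $n\le2$ and assume {\rm(F0)--(F2)}. Under the hypotheses of Theorem \ref{thm:per}, the Dirichlet problem for \eqref{eq:F} has exactly one discontinuous solution, and it is continuous.
\end{corollary}
\begin{proof}
If $w$ and $\tilde w$ are discontinuous solutions, possibly equal, then $w^*\le\tilde w_*$ by Theorem \ref{thm:plane}.
\end{proof}

\section{Equations without continuous solutions}

In this section $n\geq3$ and $\Omega=B_5$. We write $x=(x',t,y)$ with $x'\in\R^2$, $t=x_3$ and $y\in\R^{n-3}$. When $n=3$ the variable $y$ is omitted.

The idea is as follows. We put a large negative term in $F$ which is constant on long intervals of $X_{33}$. It charges the same amount to a sharp corner in $t$ as to a slight concavity. Near a height $t_j$ we cancel this charge by a positive term, which is switched on by large convexity in a horizontal direction. On the axis $x'=0$ the positive term does no more than cancel the charge. At a tiny distance $r_j$ from the axis it yields a gain of order one. Its $x$-derivatives are huge, but they are small compared with the Hessian needed to switch it on.

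\subsection{The operator}

For $j\ge1$ let $r_j=2^{-j^3}$ and $e_j=(\cos\frac{j\pi}2,\sin\frac{j\pi}2)$. For $j\geq8$ let
\[
t_j=2^{-j},\quad Q_j=2^{20j^2},\quad\ell_j=\frac{2^{-j}}{Q_j},\quad K_j=\frac{2^{-j}}{r_{j-3}^2},\quad p_j=\sum_{i=8}^jQ_i .
\]
Then $Q_j\le p_j\le2Q_j$ and $K_{j+1}\geq4K_j$. Moreover,
\begin{equation}\label{eq:par}
\frac2{\ell_j}\le\frac{Q_{j+1}}2,\qquad p_jK_jr_j^2\geq1,\qquad\sup_j\frac{p_j\ell_j^{-k}}{K_j}<\infty\ \text{ for every }k .
\end{equation}
The second inequality holds because $j^3-(j-3)^3\le9j^2$, so that $p_jK_jr_j^2\geq2^{2j^2-j}$. The third holds because $\log K_j$ grows like $j^3$, whereas $\log p_j$ and $\log(1/\ell_j)$ grow like $j^2$.

Define
\[
\Phi(s):=-2\theta(-64s)-\sum_{j\geq8}Q_j\,\theta\Big(-\frac{2s}{Q_j}-1\Big).
\]
The summands vary on disjoint intervals. So $\Phi$ is smooth and nondecreasing, and $\Phi'$ is bounded with all its derivatives. Also
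\begin{equation}\label{eq:Phi}
\Phi(0)=0,\qquad\Phi\le-2\ \text{ on }(-\infty,-\tfrac1{64}],\qquad\Phi=-2-p_j\ \text{ on }[-\tfrac12Q_{j+1},-Q_j].
\end{equation}

Fix a smooth even $\eta:\R\to[0,1]$ with $\eta=1$ on $[-1,1]$ and support in $[-2,2]$. Let
\[
\eta_j(x):=\eta\Big(\frac{t-t_j}{\ell_j}\Big)\eta\Big(\frac{|y|}{\ell_j}\Big),\qquad b_j(x):=\Big(\sqrt{p_j}\,\eta_j(x)+\sqrt{K_j}\;e_j\cdot x'\Big)^2 .
\]
The intervals $|t-t_j|\le2\ell_j$ are pairwise disjoint and do not contain $0$. Let $X[j]$ denote the diagonal entry of $X$ in the direction $e_{j-1}$. Thus $X[j]=X_{11}$ for odd $j$ and $X[j]=X_{22}$ for even $j$. Let $f(x)=(2+p_8)|x'|^2/r_{10}^2$, and fix $\xi\in C_c^\infty(B_4)$ with $0\le\xi\le1$ and $\xi=1$ in $B_3$. Our operator is
\begin{equation}\label{eq:def}
F(x,X):=\xi(x)\Big[1+f(x)+\Phi(X_{33})+\sum_{j\geq8}b_j(x)\,\theta\Big(\frac{X[j]}{K_j}-1\Big)\Big].
\end{equation}

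\begin{lemma}\label{lem:smooth}
The function $F$ satisfies {\rm(F0)} and {\rm(F3)}.
\end{lemma}
\begin{proof}
The sum in \eqref{eq:def} is locally finite since $K_j\to\infty$. Condition (F0) holds because $\xi$ and $b_j$ are nonnegative and $\Phi$ and $\theta$ are nondecreasing. We have $F(\cdot,0)=\xi(1+f)\in C_c^\infty$. By \eqref{eq:par}, in $B_4$,
\[
|D^kb_j|\le C_k\big(p_j\ell_j^{-k}+\sqrt{p_jK_j}\,\ell_j^{-k}+K_j\big)\le C_k'K_j ,
\]
with constants independent of $j$. A derivative of order $l\geq1$ in $X$ of the factor $\theta(X[j]/K_j-1)$ is $O(K_j^{-l})$, and it vanishes unless $K_j\le X[j]\le2K_j$. For a given $X$ this happens for at most two indices $j$. Hence all derivatives of $D_XF$ are bounded.
\end{proof}

From now on \eqref{eq:F} refers to the operator \eqref{eq:def}.

\begin{lemma}\label{lem:sign}
Every subsolution of \eqref{eq:F} in $\Omega$ is nonpositive in $\Omega\setminus B_4$. Every supersolution is nonnegative in $\Omega$.
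\end{lemma}
\begin{proof}
Let $u$ be a subsolution and $x_0\in\Omega\setminus B_4$. Then $F(x,\cdot)\equiv0$ for $x$ near $x_0$. If $x_\epsilon$ maximizes $u-|x-x_0|^2/\epsilon$, then $x_\epsilon\to x_0$, so $u(x_0)\le u(x_\epsilon)\le0$ for small $\epsilon$. In the same way a supersolution $v$ is nonnegative in $\Omega\setminus B_4$. At a negative minimum of $v$ in $B_4$ we would have $v(x)\geq F(x,0)\geq0$, which is impossible.
\end{proof}

\subsection{Lower bounds for supersolutions}

The barriers used here are defined only on segments and rectangles.

\begin{lemma}\label{lem:thin}
Let $v$ be a supersolution of \eqref{eq:F} in $\Omega$. Let $R\subset\Omega$ be a compact segment or rectangle with sides parallel to the axes, and let $U$ be a smooth function of the coordinates along $R$. Let $H(x,X)\le F(x,X)$ be continuous and depend on $X$ only through the entries along $R$. If $U\le H(x,D^2U)$ on $R$ and $U\le v$ on the relative boundary of $R$, then $U\le v$ on $R$.
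\end{lemma}
\begin{proof}
Suppose that $\min_R(v-U)<0$. Let $d(x)$ be the distance to the affine hull of $R$. Let $x_\epsilon$ minimize $v-U+d^2/\epsilon$ over the product of $R$ with a small closed ball in the normal variables. Along a sequence $\epsilon\to0$, the points $x_\epsilon$ converge to a minimum point $\hat x$ of $v-U$ on $R$, and $v(x_\epsilon)\to v(\hat x)$. This point lies in the relative interior of $R$. So $U-d^2/\epsilon$ is a test function at $x_\epsilon$ for small $\epsilon$, and $v(x_\epsilon)\geq H(x_\epsilon,D^2U(x_\epsilon))$. In the limit $v(\hat x)\geq U(\hat x)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:low}
Every supersolution $v$ of \eqref{eq:F} in $\Omega$ satisfies $v(r_je_j,0,0)\geq\frac34$ for all $j\geq8$.
\end{lemma}
\begin{proof}
Consider the spiral of segments
\[
S_j:=\{r_je_j+se_{j-1}:\ -r_{j-3}\le s\le r_{j-1}\}\subset\R^2,\qquad j\geq8 .
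\]
Since $e_{j-2}=-e_j$, the endpoints of $S_j$ can be written as
\[
r_{j-1}e_{j-1}-r_je_{j-2}\qquad\text{and}\qquad r_{j-3}e_{j-3}+r_je_{j-4}.
\]
For $j\geq11$ they therefore lie in $S_{j-1}$ and $S_{j-3}$ respectively.

Fix a smooth even function $\tau$ with $\tau(s)=|s|$ for $|s|\geq1$ and $0\le\tau''\le2$. Let $T_j(t)=\ell_j\tau((t-t_j)/\ell_j)$. Since $|s|\le\tau(s)\le|s|+1$,
\begin{equation}\label{eq:T}
|t|-2^{-j}\le T_j(t)\le|t|+2^{1-j}.
\end{equation}
We have $0\le T_j''\le2/\ell_j$, and $T_j''=0$ if $|t-t_j|\geq\ell_j$. By \eqref{eq:par} and \eqref{eq:Phi},
\begin{equation}\label{eq:T2}
\Phi(-T_j'')\geq-2-p_j\ \text{ everywhere},\qquad\Phi(-T_j'')=0\ \text{ if }|t-t_j|\geq\ell_j .
\end{equation}
Let $a_j=\frac34+2^{2-j}$. We prove by induction that
\begin{equation}\label{eq:ind}
v(x',t,0)\geq a_j-|t|\qquad\text{for }x'\in S_j,\ |t|\le2 .
\end{equation}
The lemma is the case $x'=r_je_j$, $t=0$. All the sets $R$ below lie in $B_3$, where $\xi=1$.

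\emph{Case 1: $8\le j\le10$.} Fix $x'\in S_j$. Then $|x'|\geq r_{10}$, so $f\geq2+p_8$ on $R=\{x'\}\times[-2,2]\times\{0\}$. Take $U=1-T_8(t)$ and $H=\xi[1+f+\Phi(X_{33})]$. By \eqref{eq:T2}, $H(x,D^2U)\geq1\geq U$ on $R$. At $|t|=2$ we have $U<0\le v$ by Lemma \ref{lem:sign}. Lemma \ref{lem:thin} and \eqref{eq:T} give $v\geq1-2^{-7}-|t|$ on $R$, which implies \eqref{eq:ind}.

\emph{Case 2: $j\geq11$.} Let $R=S_j\times[-2,2]\times\{0\}$ and $s=e_{j-1}\cdot x'$. Take
\begin{align*}
U&=a_{j-1}-2^{1-j}+K_js^2-T_j(t),\\
H&=\xi\big[1+\Phi(X_{33})+b_j(x)\,\theta(X[j]/K_j-1)\big].
\end{align*}
The terms of \eqref{eq:def} left out of $H$ are nonnegative, so $H\le F$. On $R$ we have $0\le K_js^2\le2^{-j}$. Thus \eqref{eq:T} gives
\begin{equation}\label{eq:U}
a_j-|t|\le U\le a_{j-1}-|t|\le1\quad\text{on }R .
\end{equation}
By the induction hypothesis for $j-1$ and $j-3$, we have $U\le v$ when $x'$ is an endpoint of $S_j$. By Lemma \ref{lem:sign}, the same is true when $|t|=2$.

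It remains to check that $H(x,D^2U)\geq1$ on $R$. If $|t-t_j|\geq\ell_j$, this follows from \eqref{eq:T2} and $b_j\geq0$. If $|t-t_j|\le\ell_j$, then $\eta_j=1$, $e_j\cdot x'=r_j$ and $D^2U[j]=2K_j$. Hence, by \eqref{eq:T2} and \eqref{eq:par},
\[
H(x,D^2U)\geq-1-p_j+\big(\sqrt{p_j}+\sqrt{K_j}\,r_j\big)^2\geq-1+2\sqrt{p_jK_j}\;r_j\geq1 .
\]
Lemma \ref{lem:thin} and \eqref{eq:U} now give \eqref{eq:ind}.
\end{proof}

\subsection{Upper bounds on the axis}

For $8\le N\le\infty$, let $V_N$ be the solution on $[-4,4]$ of
\[
-V_N''=\frac1{64}+\sum_{8\le j\le N}Q_j\,\eta\Big(\frac{t-t_j}{2\ell_j}\Big),\qquad V_N(\pm4)=0 .
\]
The integral of the sum is at most $\sum_j8Q_j\ell_j=\frac1{16}$, and the Green function of $[-4,4]$ is at most $2$. Therefore
\[
0\le V_N\le\tfrac18+\tfrac18=\tfrac14 .
\]
The function $V_N$ is smooth for finite $N$. The function $V_\infty$ is $C^1$, and it is smooth away from $0$. For $j\le N$ we have $V_N''\le-Q_j$ on the interval $|t-t_j|\le2\ell_j$. These intervals are disjoint, so \eqref{eq:Phi} gives
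\begin{equation}\label{eq:key}
1+\Phi(V_N''(t))+\sum_{8\le j\le N}p_j\eta_j(x)^2\le-1,
\end{equation}
where $t=0$ is excluded if $N=\infty$.

\begin{lemma}\label{lem:super}
There is a supersolution $v\geq0$ of \eqref{eq:F} in $\Omega$ with $v(0)\le\frac14$.
\end{lemma}
\begin{proof}
Let $C_0=\max\{1,\sup F(\cdot,0)\}$. Put $v=V_\infty(t)$ on the segment $\{x'=0,\ y=0,\ |t|\le4\}$, and $v=C_0$ elsewhere. Then $v$ is lower semicontinuous. Let $X$ be the Hessian of a test function touching $v$ from below at $x$.

If $x$ is not on the segment, then $X\le0$ and $F(x,X)\le C_0=v(x)$.

If $x$ is on the segment, then $f(x)=0$ and $b_j(x)=p_j\eta_j(x)^2$. We show that $F(x,X)\le0$, which is enough since $v\geq0$. If $|t|=4$, then $\xi(x)=0$. If $0<|t|<4$, then $X_{33}\le V_\infty''(t)$ and we use \eqref{eq:key}. If $t=0$, then $X_{33}\le-\frac1{64}$, because $V_\infty+t^2/128$ is concave. In this case all $\eta_j(x)$ vanish and $1+\Phi(X_{33})\le-1$.
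\end{proof}

A line with $y\neq0$ meets the supports of only finitely many $\eta_j$. On such a line the upper bound is forced on every subsolution.

\begin{lemma}\label{lem:up}
Let $n\geq4$. Every subsolution $u$ of \eqref{eq:F} in $\Omega$ satisfies $u(0,0,y_0)\le\frac14$ for $0<|y_0|<1$.
\end{lemma}
\begin{proof}
Choose a finite $N$ such that $4\ell_j<|y_0|$ for $j>N$. Then $\eta_j=0$ in $\{|y|>|y_0|/2\}$ for $j>N$. We show that $u\le V_N$ on $L=\{(0,t,y_0):|t|\le4\}$.

Suppose that $\max_L(u-V_N)>0$. By Lemma \ref{lem:sign}, the maximum is not attained at an endpoint of $L$. Let $x_\epsilon=(x_\epsilon',t_\epsilon,y_\epsilon)$ maximize
\[
u(x)-V_N(t)-\frac{|x'|^2+|y-y_0|^2}\epsilon
\]
over a thin closed cylinder around $L$. Along a sequence $\epsilon\to0$, the points $x_\epsilon$ converge to a maximum point $\hat x$ of $u-V_N$ on $L$. Moreover $u(x_\epsilon)\to u(\hat x)>0$ and $|x'_\epsilon|^2/\epsilon\to0$. For small $\epsilon$ we get $u(x_\epsilon)\le F(x_\epsilon,X)$, where $X_{11}=X_{22}=2/\epsilon$ and $X_{33}=V_N''(t_\epsilon)$.

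Only indices with $K_j<2/\epsilon$ contribute to the sum in \eqref{eq:def}. The total contribution of those with $j>N$ is at most
\[
\sum_{K_j<2/\epsilon}K_j|x'_\epsilon|^2\le\frac{4|x'_\epsilon|^2}\epsilon\to0 .
\]
For $j\le N$ we have $b_j(x_\epsilon)\to p_j\eta_j(\hat x)^2$, and $f(x_\epsilon)\to0$. By \eqref{eq:key}, the bracket in \eqref{eq:def} is negative for small $\epsilon$. Thus $u(x_\epsilon)\le0$, which contradicts $u(\hat x)>0$.
\end{proof}

We can now prove the main result of this section. It applies to $F$ itself and to all nearby operators, local or not.

\begin{theorem}\label{thm:main}
Let $n\geq3$, $\Omega=B_5$, and let $F$ be given by \eqref{eq:def}. Let $I$ be any operator such that
\begin{equation}\label{eq:pert}
\big|I(x,r,\varphi(\cdot))-r+F(x,D^2\varphi(x))\big|\le\tfrac15
\end{equation}
for all $x\in\Omega$, $r\in\R$ and $\varphi\in C_b^2(\R^n)$.
\begin{itemize}
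\item[\rm(i)] There are a subsolution $u$ and a supersolution $v$ of $I=0$ in $\Omega$ such that $u\le0\le v$ in $\Omega^c$ and $u(0)>v(0)$.
\item[\rm(ii)] If $n\geq4$, every discontinuous solution of $I=0$ in $\Omega$ is discontinuous at the origin. In particular there is no continuous viscosity solution, whatever the values in $\Omega^c$.
\end{itemize}
\end{theorem}
\begin{proof}
By \eqref{eq:pert}, subtracting $\frac15$ from a subsolution of one of the equations $I=0$ and \eqref{eq:F} gives a subsolution of the other. The same holds for adding $\frac15$ to a supersolution.

(i) Take $\psi\in C_c^\infty(B_5)$ with $0\le\psi\le1$ and $\psi=1$ in $B_4$. Let $C_0$ be as in the proof of Lemma \ref{lem:super}. Since $F$ vanishes for $x\notin B_4$, the functions $-C_0\psi$ and $C_0\psi$ are a classical subsolution and supersolution of \eqref{eq:F}. Theorem \ref{thm:per} gives a discontinuous solution $w$ of \eqref{eq:F} with $w^*\le0$ in $\Omega^c$. Lemma \ref{lem:low}, applied to $w_*$, gives $w^*(0)\geq\frac34$. Let $u=w^*-\frac15$, and let $v$ be the function of Lemma \ref{lem:super} plus $\frac15$. Then $u(0)\geq\frac{11}{20}>\frac9{20}\geq v(0)$.

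(ii) Let $w$ be a discontinuous solution of $I=0$ in $\Omega$. We apply Lemma \ref{lem:low} to $w_*+\frac15$ and Lemma \ref{lem:up} to $w^*-\frac15$. This gives
\[
w(r_je_j,0,0)\geq\tfrac{11}{20}\quad(j\geq8),\qquad w(0,0,y)\le\tfrac9{20}\quad(0<|y|<1).
\]
Both families of points accumulate at the origin.
\end{proof}

For $F$ itself, the proof shows that the barriers required by Perron's method exist with $g=0$. So the failure has nothing to do with the boundary.

\begin{corollary}\label{cor:an}
For every $n\geq3$ there is a real analytic $\tilde F$ on $\R^n\times\Sn$ which satisfies {\rm(F3)}, has $D_X\tilde F$ positive definite at every point, and is such that the conclusions of Theorem \ref{thm:main} hold for the equation $u=\tilde F(x,D^2u)$.
\end{corollary}
\begin{proof}
Let $F_1=F+\frac1{20n}\operatorname{tr}\arctan X$. The added term is bounded by $\pi/40$. Its derivative is
\[
\tfrac1{20n}(\mathrm{Id}+X^2)^{-1}=\tfrac1{20n}\operatorname{Re}\,(\mathrm{Id}+iX)^{-1},
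\]
which is bounded with all its derivatives. So $F_1$ satisfies (F3), and $D_XF_1\geq\frac1{20n}(1+|X|^2)^{-1}\mathrm{Id}$.

We use Whitney's approximation theorem \cite[Lemma 6]{Wh}. For a $C^\infty$ function $F_1$ on a Euclidean space and a positive continuous function $\varepsilon$, it gives a real analytic $\tilde F$ such that $|\partial^\alpha(\tilde F-F_1)(z)|<\varepsilon(z)$ whenever $|\alpha|\le1/\varepsilon(z)$. Take $\varepsilon=c(1+|x|^2+|X|^2)^{-1}$. Each derivative of $\tilde F-F_1$ is then bounded outside a compact set, hence everywhere. If $c$ is small, then $D_X\tilde F$ is positive definite and $|\tilde F-F|\le\frac15$.
\end{proof}

\begin{remark}\label{rem:CIL}\rm
Theorem \ref{thm:plane} is not a consequence of \eqref{eq:CIL}. Take $F$ from \eqref{eq:def} with $n=3$, and define in the plane
\[
F^\flat(x,X):=F\big((x_1,0,x_2),\operatorname{diag}(X_{11},X_{11},X_{22})\big).
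\]
It satisfies (F0) and (F3). For large $j$ divisible by $4$, let $x=(r_j,t_j)$, $y=(0,t_j)$, $X=\operatorname{diag}(2K_j,-2Q_j)$, $Y=\operatorname{diag}(3K_j,-Q_j)$ and $\alpha=2K_j$. The matrix inequalities in \eqref{eq:CIL} hold, and $\alpha|x-y|^2+|x-y|\to0$. However,
\[
F^\flat(x,X)-F^\flat(y,Y)\geq b_j(r_j,0,t_j)-b_j(0,0,t_j)\geq2 .
\]
\end{remark}

\section{Nonlocal equations of order $\sigma$}

Let $0<\sigma<2$ and $\delta_hu(x)=u(x+h)+u(x-h)-2u(x)$. We write
\[
Lu(x):=-(-\Delta)^{\sigma/2}u(x)=c_{n,\sigma}\int_{\R^n}\frac{\delta_hu(x)}{|h|^{n+\sigma}}\,dh
\]
and consider
\begin{equation}\label{eq:G}
u-G(x,Du,Lu)=0 .
\end{equation}
Here $G(x,p,s)$ is continuous, nondecreasing in $s$, and satisfies
\begin{equation}\label{eq:G1}
|G(x,p,s)-G(y,p,s)|\le\Lambda|x-y|(1+|p|+|s|).
\end{equation}
The following lemma is a standard application of doubling of variables. We include it to identify the threshold.

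\begin{lemma}\label{lem:nl}
Let $\sigma\le1$ and let $g$ be bounded and uniformly continuous. If $u$ is a subsolution and $v$ a supersolution of \eqref{eq:G} in $\Omega$, and $u\le g\le v$ in $\Omega^c$, then $u\le v$.
\end{lemma}
\begin{proof}
Suppose that $m=\sup(u-v)>0$. For small $\epsilon$, the function $u(x)-v(y)-|x-y|^2/(2\epsilon)$ attains its maximum over $\R^n\times\R^n$ at a point $(x,y)\in\Omega\times\Omega$. Moreover $|x-y|^2/\epsilon\to0$ as $\epsilon\to0$. At this point, for all $h$,
\[
\delta_hu(x)\le\delta_hv(y),\qquad\delta_hu(x)\le\min\{|h|^2/\epsilon,C\},\qquad\delta_hv(y)\geq-\min\{|h|^2/\epsilon,C\}.
\]
So $Lu(x)\in[-\infty,C\epsilon^{-\sigma/2}]$ and $Lv(y)\in[-C\epsilon^{-\sigma/2},\infty]$ are well defined, and $Lu(x)\le Lv(y)$. Choose $s$ between them with $|s|\le C\epsilon^{-\sigma/2}$, and put $p=(x-y)/\epsilon$.

We test $u$ with the function equal to the touching paraboloid in $B_r(x)$ and to $u$ elsewhere. This is allowed by approximation, see \cite{BI}. Letting $r\to0$ and using the monotonicity of $G$, we get $u(x)\le G(x,p,s)$. Similarly $v(y)\geq G(y,p,s)$. By \eqref{eq:G1},
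\[
m\le\Lambda|x-y|\big(1+|x-y|/\epsilon+C\epsilon^{-\sigma/2}\big).
\]
The right side tends to $0$ because $\sigma\le1$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:nl}
Let $n\geq2$ and $1<\sigma<2$. There is a $C^\infty$ function $G$, nondecreasing in $s$ and globally Lipschitz in $(p,s)$, with $|D_x^kG|\le C_k(1+|p|+|s|)$ for every $k$, such that the conclusion of Lemma \ref{lem:nl} fails in $\Omega=B_1$.
\end{theorem}
\begin{proof}
Fix $\gamma\in(1,\sigma)$. Let $\langle p\rangle=(1+|p|^2)^{1/2}$ and $\lambda(p)=(1+\log\langle p\rangle)^3$. Take $\Gamma\in C_c^\infty(\R^n;\R^n)$ with $|\Gamma|\le1$ and $\Gamma(z)=z$ for $|z|\le\frac12$. Define
\[
G(x,p,s):=f_0(x)-\langle p\rangle+\theta\Big(\frac s{\langle p\rangle^\gamma}-1\Big)\Big(\langle p\rangle+\Gamma(\lambda(p)x)\cdot p\Big),
\]
where $f_0\in C_c^\infty(\R^n)$, with $f_0\geq0$ and $f_0(0)=0$, is chosen below.

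The last factor is nonnegative, so $G$ is nondecreasing in $s$. The derivatives $\partial_sG$ and $D_pG$ are bounded. Indeed $s\le2\langle p\rangle^\gamma$ where $\theta'\ne0$, $\lambda|x|$ is bounded where $D\Gamma\neq0$, and $|p||D\lambda|\le3\lambda$. Where $\theta\neq0$ we have $\lambda^k|p|\le C_k\langle p\rangle^\gamma\le C_ks$. This gives the bounds on $D_x^kG$.

Let $\beta_0=(\sigma-\gamma)/2$ and $\omega(r)=\int_0^{\beta_0}r^\beta\,d\beta$. Put $u(x)=1+\psi(x)\omega(|x|)$, where $\psi\in C_c^\infty(\R^n)$ equals $1$ in $B_2$. For $n\geq2$ and $0<\beta<\sigma$ one has $L|x|^\beta=c_\beta|x|^{\beta-\sigma}$ with $c_\beta>0$, by the classical formula for Riesz kernels \cite{La}. Hence, as $r=|x|\to0$,
\[
Lu(x)\geq c\,r^{\beta_0-\sigma}-C,\qquad|Du(x)|=\omega'(r)\sim\frac1{r\log^2(1/r)},\qquad\lambda(Du(x))\sim\log^3(1/r).
\]
Since $\sigma-\beta_0>\gamma$, for small $r$ we have $Lu\geq2\langle Du\rangle^\gamma$ and $\lambda r\le\frac12$. Then
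\[
G(x,Du,Lu)\geq\lambda\,r\,\omega'(r)\sim\log(1/r).
\]
Thus $G(x,Du,Lu)\geq2\geq u$ for $0<|x|\le r_0$, where $r_0$ does not depend on $f_0$. We choose $f_0\geq2+\langle Du\rangle$ on $\{r_0\le|x|\le1\}$. Then $G(x,Du,Lu)\geq u$ in $B_1\setminus\{0\}$. No test function touches $u$ from above at the origin, since $\omega(r)/r\to\infty$. So $u$ is a subsolution in $B_1$.

Let $v(0)=0$, and let $v=\max\{\sup u,\sup f_0\}$ elsewhere. We have $G(0,p,s)\le0$ and $G(x,0,s)\le f_0(x)$ for all $x,p,s$. Therefore $v$ is a supersolution. With $g=u$ we have $u\le g\le v$ in $B_1^c$, but $u(0)=1>v(0)$.
\end{proof}

\begin{remark}\rm
In Theorem \ref{thm:nl} the mixed derivative $D_xD_pG$ is unbounded. The operator of Section 4 has no gradient dependence, and all its mixed derivatives are bounded. This is why its construction is longer.
\end{remark}

\end{document}
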